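# Reptation Exponents for a Melt of Uncrossable Gaussian Chains: Slow Linking Variables and Cubic Relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a three-dimensional gas of Gaussian chains with $N$ beads at fixed bead density. Every chain moves by local reversible updates, and the only interaction is that bonds cannot pass through one another. No tube and no fixed obstacle is assumed. In periodic boxes of polynomial size, we prove that the end-to-end vector relaxes in time $N^{3+o(1)}$ and that the diffusivity on longer polynomial time scales is $N^{-2+o(1)}$. These are the reptation exponents of de Gennes, and they hold at every positive density. The slowdown follows from a multiscale construction of slow variables out of Gauss linking integrals. The matching bounds follow by transporting a kink along the chain.

**Keywords:** polymer melt, reptation, entanglement, Gauss linking integral, tagged particle, corrector

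**MSC Classification:** 82D60, 60K35, 82C22, 60J25

## 1. Introduction

We consider long flexible chains that overlap freely but cannot cross. Without this constraint, the standard description of a chain is the Rouse equation [15],
$$dx_i=(x_{i+1}-2x_i+x_{i-1})\,dt+\sqrt2\,dB_i .$$
Its relaxation time is of order $N^2$ and its diffusion coefficient is of order $N^{-1}$. For one chain among fixed obstacles, de Gennes [2] predicted instead
$$\tau\asymp N^3,\qquad D\asymp N^{-2}.\tag{1.1}$$
Tube theory [5] extends (1.1) to melts by postulating that the surrounding chains act as such obstacles.

In a melt, however, the obstacles follow the same dynamics as the chain they are supposed to confine. Their slowness is part of what must be proved. Deriving (1.1) from uncrossability alone is a long-standing problem of polymer dynamics; see [3, 11]. We solve it at the level of exponents for infinitely thin Gaussian chains. The equilibrium state of this model is an ideal gas, so the entire effect is dynamical.

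**Contributions.**

(i) *Slowdown.* The mean square displacement of every bead is at most $N^{1-\varepsilon/300}+tN^{-2+\varepsilon}$ (Theorem 2.1). Thus a chain keeps its macroscopic position and shape until time $N^{3-o(1)}$.

(ii) *Escape.* After time $N^{3+\varepsilon}$ the end-to-end vector has decorrelated, and the mean square displacement is at least $tN^{-2-\varepsilon}$ at polynomial times (Theorem 2.2).

**Main ideas.** The linking integral of two open strands changes only through their ends. Suppose that slow variables tell us which substrands of length $g$ are close. We can then cut two longer strands, of length $Kg$, at places where they are far apart, and obtain a slow linking integral. Two strands are close when many other strands link both of them, and this gives a proximity variable at scale $Kg$.

A martingale cancellation shows that its squared gradient gains a factor $K^{-3}$. Iteration produces the exponent $3$. Harmonic coordinates then turn slow proximities into slow positions.

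**Related literature.** Rigorous results on reptation have concerned single-chain models in which the tube is built in. The closest is the work of Prähofer and Spohn [14] on the $N^{-2}$ law in the Rubinstein–Duke model. For mobile chains, the evidence comes from simulations [11, 12] and approximate closures. The latter include the theories of Sussman and Schweizer [16] and Dell and Schweizer [3]. The tube picture itself is still debated [17]. We know of no earlier proof that uncrossability changes the Rouse exponents when all chains move.

Edwards [6] introduced Gauss integrals into polymer statistics. Iwata and Edwards [9] proposed localized Gauss integrals as a description of entanglements, and our cluster integrals are a version of that idea. See [1] for recent work on linking and the entanglement length. We also use correctors for reversible processes [10, 13], variance bounds for correctors in the spirit of [8], and comparison of Dirichlet forms [4].

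**Organization.** Section 2 defines the model and states the results. Section 3 collects random walk estimates. Sections 4 and 5 prove the two theorems. The appendices contain a lower bound on linking and an elliptic estimate.

**Notation.** An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. Put $\Lambda=N^\eta$. We write $U\lesssim V$, or $U=O_*(V)$, if $|U|\le\Lambda^CV$ w.o.p., where $C$ may depend on $\varepsilon$ but not on $\eta$. The parameter $\eta>0$ is chosen last, so $\Lambda^C$ is smaller than any previously fixed positive power of $N$.

Polynomially many such bounds hold simultaneously. For variables whose moments are polynomially bounded, they pass to expectations and conditional expectations up to errors $O(N^{-D})$, which we omit.

## 2. Setting and main results

### 2.1. Equilibrium and dynamics

Fix $\rho>0$ and $B\ge1$, and let $N\le L\le N^B$. A *chain* is a polygon $(x_1,\dots,x_N)$ in $\mathbb R^3$, modulo translations in $L\mathbb Z^3$. Under its law $\mu_N$, the first bead is uniform on the torus and the bonds are independent standard Gaussian vectors.

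The equilibrium melt $X$ consists of a Poisson number, with mean $\rho L^3/N$, of independent chains, together with one independent tagged chain. We view it as a periodic configuration in $\mathbb R^3$.

Given a polygon $y$ with $N-1$ beads, *slot* $l$ is the place between $y_l$ and $y_{l+1}$. Slots $0$ and $N-1$ lie beyond the ends. For interior slots put
$$\pi_l=\mathcal N\big(\tfrac12(y_l+y_{l+1}),\tfrac12I\big),\qquad m_l=2^{-3/2}e^{|y_{l+1}-y_l|^2/4}.$$
For end slots, $\pi_l$ is the standard Gaussian centered at the end bead and $m_l=1$. Inserting a bead $v$ in any slot $l$ gives $\mu_N(dx)=m_l\,\mu_{N-1}(dy)\pi_l(dv)$.

On every chain, each of the following moves is attempted at rate one.

- **Bead move at $i$.** Resample $x_i$ from its conditional law given its neighbors. The bead travels straight to its new position.
- **Kink move at $(i,i+1)$.** Erase one of these two beads, chosen uniformly. It occupied a slot $l$ adjacent to the other bead $y_i$. Propose a bead $v'\sim\pi_{l'}$ in the other adjacent slot $l'$, and accept with probability $\min(1,m_{l'}/m_l)$. Geometrically, the erased bead travels straight to $y_i$, and then the bead at $y_i$ travels straight to $v'$.

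A move is cancelled if, during the motion, two bonds meet at a point interior to both. The moves satisfy detailed balance, and the reverse of a move retraces the same motion. The melt is therefore reversible, and we start it in equilibrium.

For each move $z$, let $X^z$ be its outcome before the crossing rule is applied, using independent randomness for different $z$. Each $X^z$ has the law of $X$. The Dirichlet form is
$$\mathcal E(F)=\tfrac12\,\mathbb E\sum_z\mathbf 1_{\{z\text{ is not cancelled}\}}|F(X^z)-F(X)|^2 .$$

### 2.2. Main results

Let $x_i(t)\in\mathbb R^3$ be the unwrapped beads of the tagged chain. Put $\mathbf R=x_N-x_1$ and
$$\mathsf C_N(t)=\frac{\mathbb E[\mathbf R(t)\cdot\mathbf R(0)]}{\mathbb E|\mathbf R|^2}.$$
In both theorems, $\varepsilon\in(0,1)$ and $N\ge N_0(\varepsilon,\rho,B)$.

**Theorem 2.1 (Slowdown by uncrossability).** *For every $i$ and every $t\ge0$,*
$$\mathbb E|x_i(t)-x_i(0)|^2\le N^{1-\varepsilon/300}+tN^{-2+\varepsilon}.$$

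**Theorem 2.2 (Escape by reptation).** *If $t\ge N^{3+\varepsilon}$, then $\mathsf C_N(t)\le N^{-\varepsilon/4}$. If also $t\le N^B$, then for every $i$,*
$$\mathbb E|x_i(t)-x_i(0)|^2\ge tN^{-2-\varepsilon}.$$

**Corollary 2.3 (Reptation exponents).** *For every $\rho>0$ and every fixed $s>3$,*
$$\inf\{t:\mathsf C_N(t)\le e^{-1}\}=N^{3+o(1)},\qquad \frac{\mathbb E|x_i(N^s)-x_i(0)|^2}{6N^s}=N^{-2+o(1)} .$$

Indeed, $B$ may be increased freely, and Theorem 2.1 gives
$$1-\mathsf C_N(t)=\frac{\mathbb E|\mathbf R(t)-\mathbf R(0)|^2}{6(N-1)}\le N^{-\varepsilon/300}+tN^{-3+\varepsilon}.$$

**Remark 2.4.** The proof of Theorem 2.1 also applies without kink moves, and when a chain may cross itself. Kink moves are needed in our proof of Theorem 2.2.

## 3. Random walk and Dirichlet form preliminaries

**Lemma 3.1.** *The following hold for all chains, all index intervals $I,J$, and all $1\le r\le N$.*

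(i) *W.o.p., $|x_i-x_l|\le\Lambda|i-l|^{1/2}$.*

(ii) *Every ball of radius $r$ contains $O_*(r^2)$ beads of any one chain and $O_*(r^3)$ beads in total.*

(iii) *For distinct chains $x,x'$,*
$$\#\{(i,j)\in I\times J:|x_i-x'_j|\le r\}\lesssim r^3\min(|I|,|J|)^{1/2}.$$

*Proof.* Part (i) is a Gaussian tail bound. For the other parts we use Khasminskii's inequality: if $V\ge0$ and $\sup_u\mathbb E_u\sum_jV(x_j)\le v$, then $\mathbb E(\sum_jV(x_j))^p\le p!\,v^p$.

A walk started at $u$ visits $B(u',r)$ at most $Cr^3/(r+|u-u'|)$ times in expectation. Together with a union bound over a grid of centers, this proves the first claim in (ii). The second follows from Bernstein's inequality for the independent chains.

For (iii), assume $|I|\le|J|$, condition on $x$, and take $V=\sum_{i\in I}\mathbf 1_{B(x_i,r)}$. By (ii), $\sup_u\sum_{i\in I}(1+|u-x_i|)^{-1}\lesssim|I|^{1/2}$, so $v\lesssim r^3|I|^{1/2}$. ∎

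Let $\Omega$ be the solid angle form on $\mathbb R^3\setminus\{0\}$, divided by $4\pi$. It is closed, and $|\Omega(u)|\le|u|^{-2}$. For two distinct, linearly interpolated chains, the Gauss integral of bonds $i$ and $j$ is
$$\omega_{ij}=\int_{[i,i+1]\times[j,j+1]}F^*\Omega,\qquad F(s,t)=x(s)-x'(t).$$
It is the normalized solid angle of a parallelogram. Hence $|\omega_{ij}|\le\frac12$ and $|\omega_{ij}|\lesssim(1+|x_i-x'_j|)^{-2}$.

**Lemma 3.2.** *Given either chain, the $\omega_{ij}$ are martingale differences along the other chain, in either direction. Let $|J|\le|I|$, and put $\Delta_j=\psi_j\sum_{i\in I}\varphi_i\omega_{ij}$ with deterministic weights bounded by one. Then*
$$\sum_{j\in J}|\Delta_j|\lesssim|J|^{1/2},\qquad\Big|\sum_{j\in J}\Delta_j\Big|\lesssim|J|^{1/4}.\tag{3.1}$$

*Proof.* Up to a fixed sign, $\omega_{ij}$ is the line integral along one bond of the Biot–Savart field $\mathbf b$ of the other. This field is locally integrable and divergence free. For a standard Gaussian $\xi$, integration by parts therefore gives $\mathbb E[\mathbf b(u+s\xi)\cdot\xi]=0$ for $s>0$. This is the martingale property.

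Let $d_j=\min_{i\in I}|x_i-x'_j|$. For dyadic $r\ge1$, stop the martingale $\sum_i\varphi_i\omega_{ij}$ when $x_i$ enters $B(x'_j,r)$. By Lemma 3.1(ii), its quadratic variation is
$$O_*\Big(\sum_i(r+|x_i-x'_j|)^{-4}\Big)=O_*(r^{-2}).$$
Without stopping it is $O_*(1)$. Burkholder's inequality now gives $|\Delta_j|\lesssim(1+d_j)^{-1}$.

Next, $\#\{j\in J:d_j\le r\}\lesssim r|J|^{1/2}$. This is trivial if $r^2>|J|$. Otherwise each such $x'_j$ is within $O_*(r)$ of at least $r^2$ beads indexed by $I$, and Lemma 3.1(iii) applies. Dyadic summation bounds both $\sum|\Delta_j|$ and $\sum\Delta_j^2$ by $O_*(|J|^{1/2})$. A second use of Burkholder's inequality finishes the proof. ∎

A *$g$-strand* $a$ is a piece of a chain made of $g$ consecutive bonds. Its first bead is $x_a$. The *location* of a move is the position of its first bead.

Let $f$ be a function of a specified family of strands and chains. We set $D_zf=f(X^z)-f(X)$ if the move $z$ causes no crossing between members of the family lying on different chains. Otherwise we set $D_zf=0$. Thus $D_zf$ does not depend on chains outside the family. Put $\|Df\|^2=\sum_z|D_zf|^2$.

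**Lemma 3.3.** *If $\Phi=x_i+f(X)$ with $f$ bounded, then $\mathbb E|\Phi(t)-\Phi(0)|^2\le t\,\mathbb E\|D\Phi\|^2$.*

*Proof.* Write $\Phi(t)-\Phi(0)$ as a martingale $M_t$ plus the integral of its drift. For the time-reversed process, $\Phi(0)-\Phi(t)$ is a martingale $M_t^*$ plus the same integral. Hence $\Phi(t)-\Phi(0)=\frac12(M_t-M_t^*)$, as in [13]. Both martingales have second moment at most $t\,\mathbb E\|D\Phi\|^2$. ∎

## 4. Proof of Theorem 2.1

We construct $f$ so that both $f$ and $D(x_i+f)$ are small. The tagged chain is omitted until the last step.

### 4.1. Slow variables at each scale

Put
$$K=\lceil N^{\varepsilon/100}\rceil,\qquad g_k=K^k,\qquad\gamma_k=(g_{20}/g_k)^{3/2},$$
and let $m$ be the largest integer with $g_m\le N/K$. Give each chain an independent uniform color in $\{21,\dots,m+1\}$. Colors do not affect the dynamics. They provide independence between scales.

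**Proposition 4.1.** *Let $20\le k\le m$ and $g=g_k$. For $g$-strands $a,b$ of colors greater than $k$, there are functions $y(a)\in\mathbb R^3$ and $\chi(a,b)\in[0,1]$. They depend only on the indicated strands and on the chains of colors at most $k$. There are also deterministic radii $\Lambda\sqrt g\le r_k\le R_k\lesssim\sqrt g$ such that, w.o.p.:*

(i) *$|y(a)-x_a|\le r_k$. Moreover, $\chi(a,b)=1$ if $|x_a-x_b|\le100r_k$, and $\chi(a,b)=0$ if $|x_a-x_b|\ge R_k$.*

(ii) *$D_zy(a)$ and $D_z\chi(a,b)$ vanish unless $z$ is located within $R_k$ of $x_a$.*

(iii) *$\|D\chi(a,b)\|\lesssim\gamma_k$ and $\|Dy(a)\|\lesssim K^{-3}g^{3/4}\gamma_k$.*

For $k=20$, take $r_k=\Lambda\sqrt g$, $R_k=200r_k$, and
$$y(a)=x_a,\qquad\chi(a,b)=\min\{1,(101-|x_a-x_b|/r_k)_+\}.$$
In Sections 4.2–4.5 we assume the proposition at a level $k<m$ and write
$$g=g_k,\qquad G=Kg,\qquad\gamma=\gamma_k,\qquad R=10\Lambda\sqrt G .$$
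Note that $g^{1/4}\ge K^5$. All constructions commute with translations. They involve distances $O_*(\sqrt N)\ll L$, so we use nearest periodic images throughout.

### 4.2. A corrected linking integral

Let $a,c$ be $G$-strands of distinct chains, of colors greater than $k$, with $|x_a-x_c|\le2R$. Cut them into $g$-strands $a_p,c_q$, where $0\le p,q<K$. This divides the parameter square into cells $Q=(p,q)$. Put $F(s,t)=a(s)-c(t)$ and
$$I_Q=\int_QF^*\Omega,\qquad\chi_Q=\chi(a_p,c_q),\qquad w_Q=\varphi_p\varphi_q,\qquad\varphi_p=(1-|4p/K-2|)_+ .$$
The uncorrected linking integral is
$$\ell(a,c)=\sum_Qw_QI_Q .$$

Call $Q$ *near* if $|x_{a_p}-x_{c_q}|\le2R_k$. All other cells have $\chi_Q=0$, both in $X$ and in every $X^z$. A near cell contains $g^2$ pairs of beads at distance at most $4R_k$. Lemma 3.1(iii) therefore shows that
$$\text{every }n\times n\text{ block of cells contains }O_*(\sqrt n)\text{ near cells.}\tag{4.1}$$
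In particular, there is a deterministic integer $H\lesssim1$ such that w.o.p. every connected set of near cells has diameter less than $H$.

We first make the weight constant on clusters. For $0<\lambda<1$, let $\mathcal C_\lambda(Q)$ be the connected component of $Q$ in
$$\{Q':\chi_{Q'}>\lambda,\ |Q'-Q|_\infty\le H\},$$
with $\mathcal C_\lambda(Q)=\{Q\}$ if $\chi_Q\le\lambda$. Define
$$W_Q=\int_0^1\max_{Q'\in\mathcal C_\lambda(Q)}w_{Q'}\,d\lambda .$$
Then $W$ vanishes near the boundary of the square, $W_Q=w_Q$ unless $Q$ is near, and
$$|W_Q-w_Q|\lesssim K^{-1},\qquad|D_zW_Q|\lesssim K^{-1}\sum_{|Q'-Q|_\infty\le H}|D_z\chi_{Q'}|.\tag{4.2}$$
Adjacent cells with $\chi=1$ have the same value of $W$.

Next we attach the cuts to the slow positions. For a grid vertex $\nu=(p,q)$, put $Y_\nu=y(a_p)-y(c_q)$. For a grid edge $e$ from $\nu$ to $\nu'$, let $\Gamma_e$ be the loop formed by the arc $F(e)$ and the segments
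$$F(\nu')\to Y_{\nu'}\to Y_\nu\to F(\nu).$$
If the convex hull of $\Gamma_e$ avoids the origin, let $\beta_e$ be the flux of $\Omega$ through a surface spanning $\Gamma_e$ inside that hull. Otherwise put $\beta_e=0$. With the boundary orientation on each cell, define
$$\tilde\ell(a,c)=\sum_QW_Q\Big(I_Q-\sum_{e\subset\partial Q}\beta_e\Big).$$
Finally, with a superscript $z$ denoting evaluation in $X^z$, put
$$u_z=\sum_Q|D_z\chi_Q|,\qquad v_z=g^{-1/2}\sum_p\big(|D_zy(a_p)|+|D_zy(c_p)|\big),\qquad P_z=\sum_Q(D_zW_Q)I_Q^z .$$
By (4.1) and the induction hypothesis,
$$u_z\lesssim\sqrt K,\qquad v_z\lesssim K,\qquad\|u\|\lesssim\sqrt K\,\gamma,\qquad\|v\|\lesssim K^{-2}g^{1/4}\gamma.\tag{4.3}$$
Lemma 3.2 gives $|I_Q|\lesssim g^{1/4}$ and $|\ell|\lesssim G^{1/4}$. Hence
$$|P_z|\le\sum_Q|D_zW_Q||I_Q^z|\lesssim g^{1/4}u_z/K.\tag{4.4}$$

**Lemma 4.2.** *We have $|\tilde\ell-\ell|\lesssim g^{1/4}$, and $|\tilde\ell|\lesssim K^2$ if $|x_a-x_c|\ge R/2$. For a move causing no crossing,*
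$$D_z\tilde\ell=P_z+O_*(u_z/K+v_z).\tag{4.5}$$
*In particular, $|D_z\tilde\ell|\lesssim g^{1/4}$.*

*Proof.* **Step 1: sizes.** Let $\partial W=\sum_QW_Q\,\partial Q$. This is a cycle on the grid, and its coefficients are $O_*(K^{-1})$. Only edges in its support contribute to the $\beta$ terms.

Such an edge $e$ borders a cell with $\chi_Q<1$, at whose corner $|F|>100r_k$. Thus $\Gamma_e$, $\Gamma_e^z$ and the motion of $F(e)$ all lie in a ball of radius $10r_k$ on which $|\Omega|\le1/g$.

The arc $F(e)$ and its chord bound a surface of area $O_*(g)$ in their convex hull. To see this, subdivide the arc dyadically. By Lemma 3.1(i), the triangles of each generation have total area $O_*(g)$, and there are $O(\log g)$ generations. It follows that $|\beta_e|+|\beta_e^z|\lesssim1$.

The same argument applied to $F(\partial Q)$ gives $|I_Q|\lesssim1$ whenever $|x_{a_p}-x_{c_q}|>100r_k$. This covers all cells if $|x_a-x_c|\ge R/2$, and then $|\tilde\ell|\lesssim K^2$. In general, (4.1) and (4.2) give
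$$|\tilde\ell-\ell|\lesssim K^{-1/2}g^{1/4}+K\lesssim g^{1/4}.$$

**Step 2: variation at fixed $W$.** Let $\sigma_e$ be the flux swept by $F(e)$ during the move. There is no crossing, so $F$ avoids the origin throughout. With consistent orientations, Stokes' theorem gives
$$I_Q^z-I_Q=\sum_{e\subset\partial Q}\sigma_e .$$
Let $\tau_e$ be the flux swept by the segment $[Y_\nu,Y_{\nu'}]$ as it moves linearly to $[Y^z_\nu,Y^z_{\nu'}]$. On the ball of Step 1, $\Omega$ is exact. Hence, for $e$ in the support of $\partial W$,
$$\sigma_e-(\beta_e^z-\beta_e)=\tau_e+\theta_{\nu'}-\theta_\nu .$$
Here $\theta_\nu$ is the flux through the suitably oriented loop formed by the trajectories of $F(\nu)$ and $Y_\nu$ and the two segments joining them. It depends only on the vertex.

The vertex terms cancel because $\partial W$ is a cycle. The variation at fixed $W$ is therefore $\sum_e(\partial W)_e\tau_e$. Since
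$$|\tau_e|\lesssim g^{-1/2}(|D_zY_\nu|+|D_zY_{\nu'}|),$$
this variation is $O_*(v_z)$.

**Step 3: variation of $W$.** Replacing $W$ by $W^z$ adds
$$P_z-\sum_e(\partial W^z-\partial W)_e\,\beta_e^z .$$
By (4.2) and Step 1, applied in both $X$ and $X^z$, the last sum is $O_*(u_z/K)$. ∎

Define
$$Z(a,c)=\big(|\tilde\ell(a,c)|-g^{1/4}\big)_+^2,\qquad Z^\circ(a,c)=\ell(a,c)^2$$
if $|x_a-x_c|\le R$, and set both to zero otherwise. By Lemma 4.2, $Z$ already vanishes w.o.p. when $|x_a-x_c|\ge R/2$. The cutoff therefore does not contribute to $DZ$.

The derivative of $(|s|-g^{1/4})_+^2$ is $2s+O(g^{1/4})$. Lemma 4.2 and (4.3)–(4.4) thus give
$$Z^\circ\lesssim\sqrt G,\qquad|Z-Z^\circ|+|D_zZ|\lesssim g^{1/4}G^{1/4},\qquad\|DZ\|\lesssim\sqrt G\,\gamma.\tag{4.6}$$
For moves causing no crossing, they also give
$$D_zZ=2\ell P_z+O_*\big(\sqrt g\,u_z/K+G^{1/4}v_z\big).\tag{4.7}$$

### 4.3. Averages over probes

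A *probe* is a $G$-strand of color $k+1$ whose first index lies in $G\mathbb Z\cap[1,N/2]$. Let $\varrho\asymp1/G$ be the mean number of probes per unit volume. By Lemma 3.1, a ball of radius $R$ contains the first beads of $O_*(\sqrt G)$ probes, and $O_*(1)$ of these lie on any one chain.

Let $T$ be an integer with $R^2\le T\le\min(K^2G,N/8)$. For a probe $c$, let $c^+$ be the $G$-strand beginning $T$ steps after the end of $c$. For $G$-strands $a,b$ of colors greater than $k+1$, put
$$S_a=\sum_cZ(a,c),\qquad S_{ab}=\sum_cZ(a,c)Z(b,c^+).$$
Also put
$$\kappa_a=\int_{|x-x_a|\le R}\mathbb E_x\,\ell(a,c)^2\,dx,$$
where under $\mathbb E_x$ the strand $c$ is an independent Gaussian walk started at $x$. Lemma A.1 shows that $\kappa_a\gtrsim G^2$.

**Lemma 4.3.** *We have $G\lesssim S_a\lesssim G$ and*
$$\varrho(2\pi T)^{3/2}\frac{S_{ab}}{S_aS_b}=e^{-|x_a-x_b|^2/2T}+O(R/\sqrt T)+O_*(K^{-1/4}).\tag{4.8}$$

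*Proof.* First replace $Z$ by $Z^\circ$. Condition on $a,b$ and on the number of chains of color $k+1$. This number equals its mean times $1+O_*(N^{-1})$. The two sums are now sums over independent chains. By (4.6), their fluctuations are $O_*(G^{3/4})$ and $O_*(G^{5/4})$, respectively.

Up to the factor $1+O_*(N^{-1})$, their means are $\varrho\kappa_a$ and
$$\varrho\iint(2\pi T)^{-3/2}e^{-|x-x'|^2/2T}\,\nu_a(dx)\,\nu_b'(dx').$$
Here $\nu_a$ is the distribution of the last bead of a strand started from Lebesgue measure, weighted by $Z^\circ(a,\cdot)$. Similarly, $\nu_b'$ is that of the first bead, weighted by $Z^\circ(b,\cdot)$. Their masses are $\kappa_a$ and $\kappa_b$. Up to negligible errors, they are supported within $2R$ of $x_a$ and $x_b$. The second mean is therefore
$$\varrho\kappa_a\kappa_b(2\pi T)^{-3/2}\big[e^{-|x_a-x_b|^2/2T}+O(R/\sqrt T)\big],$$
and its prefactor is $\gtrsim G^3T^{-3/2}\ge K^{-3}G^{3/2}$.

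By Bernstein's inequality, $O_*(G^2T^{-3/2})$ probes satisfy both distance cutoffs. Hence, by (4.6), restoring $Z$ changes the two sums by $O_*(K^{-1/4}G)$ and $O_*(K^{-1/4}G^3T^{-3/2})$. These errors dominate the fluctuations, since $G^{1/4}\ge K^5$. ∎

### 4.4. The gain between scales

**Lemma 4.4.** $\|DS_{ab}\|\lesssim G^{3/2}K^{-3/2}\gamma$.

*Proof.* **Step 1: separation of supports.** Let $u^c$ and $P^c$ denote the vectors $u$ and $P$ for the pair $(a,c)$, taken to be zero for distant pairs. We claim that
$$\Big\|\sum_cu^c\Big\|\lesssim\sqrt G\,\gamma.\tag{4.9}$$
For fixed $p$, only $O_*(\sqrt g)$ substrands $c_q$ of probes are near $a_p$. The vector $\sum_{c,q}|D\chi(a_p,c_q)|$ thus has norm $O_*(\sqrt g\,\gamma)$. It is supported on moves within $R_k$ of $x_{a_p}$. By Lemma 3.1(ii), each move lies in $O_*(1)$ of these $K$ supports. This proves (4.9).

**Step 2: the main term.** For a move causing no crossing,
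$$D_zS_{ab}=\sum_cZ(b,c^+)D_zZ(a,c)+\sum_cZ^z(a,c)D_zZ(b,c^+).\tag{4.10}$$
By (4.6), each undifferentiated factor equals the corresponding $Z^\circ$ up to $O_*(g^{1/4}G^{1/4})$. By (4.4) and (4.7), the first sum is $2\sum_C\xi^C_z$ plus an error. Here $C$ runs over the chains of color $k+1$, and
$$\xi^C=\sum_{c\subset C}Z^\circ(b,c^+)\,\ell(a,c)\,P^c .$$
By (4.3) and (4.9), the norm of the error is
$$O_*\Big(\sqrt G\,\frac{\sqrt g}{K}\,\sqrt G\,\gamma+G^{5/4}K^{-2}g^{1/4}\gamma\Big)=O_*(G^{3/2}K^{-3/2}\gamma).$$

Let $\mathcal G$ be generated by the numbers of chains of each color, and by all chains of colors other than $k+1$ together with their moves. Given $\mathcal G$, the vectors $\xi^C$ are independent. Only $O_*(\sqrt G)$ of them are nonzero, and each has norm $O_*(G\gamma)$. The Marcinkiewicz–Zygmund inequality in Hilbert space gives
$$\Big\|\sum_C\big(\xi^C-\mathbb E[\xi^C\mid\mathcal G]\big)\Big\|\lesssim G^{5/4}\gamma\le G^{3/2}K^{-3/2}\gamma .$$

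**Step 3: cancellation in the mean.** Fix $c\subset C$ and a cell $Q=(p,q)$ within distance $H$ of the support of $w$. Let $J$ index the bonds of the substrands $c_{q'}$ with $|q'-q|\le H+1$. Let $\mathcal F$ be generated by $\mathcal G$, these substrands, and the auxiliary randomness of the moves of $C$.

Then $(D_zW_Q)I_Q^z$ is $\mathcal F$-measurable for every $z$. On the event that it is nonzero for some $z$, we claim that
$$\big|\mathbb E[Z^\circ(b,c^+)\ell(a,c)\mid\mathcal F]\big|\lesssim g^{1/4}\sqrt G.\tag{4.11}$$
We may truncate $Z^\circ$ at its bound $\Lambda^C\sqrt G$. Write $\ell=\sum_j\Delta_j$ as in Lemma 3.2, and split the sum into three parts.

- The terms before $J$ form a backward martingale. Given $\mathcal F$, they are independent of $c^+$, so they contribute zero.
- The terms in $J$ sum to $O_*(g^{1/4})$ by (3.1). They contribute $O_*(g^{1/4}\sqrt G)$.
- For $j$ after $J$, let $f_j(x)$ be the conditional mean of $Z^\circ(b,c^+)$ given that bead $x_{j+1}$ of $C$ equals $x$. At least $T\ge G$ Gaussian steps separate this bead from $c^+$, so $\|\nabla f_j\|_\infty\lesssim1$. By the martingale property,
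$$\mathbb E[\Delta_jZ^\circ(b,c^+)\mid\mathcal F]=\mathbb E\big[\Delta_j\big(f_j(x_{j+1})-f_j(x_j)\big)\mid\mathcal F\big].$$
By the first bound in (3.1), these terms sum to $O_*(\sqrt G)$.

This proves (4.11). Combining it with (4.4), Jensen's inequality and (4.9), we obtain
$$\Big\|\sum_C\mathbb E[\xi^C\mid\mathcal G]\Big\|\lesssim\frac{\sqrt{gG}}{K}\,\mathbb E\Big[\Big\|\sum_cu^c\Big\|\,\Big|\,\mathcal G\Big]\lesssim G^{3/2}K^{-3/2}\gamma .$$
The second sum in (4.10) is treated in the same way, reading $C$ backwards. ∎

### 4.5. Completion of the induction

*Proof of Proposition 4.1.* Put $r_{k+1}=2R$ and $T=\lceil\Lambda R^2\rceil$. By Lemma 4.3, $S_{ab}\gtrsim G^{3/2}$ whenever $|x_a-x_b|\le100r_{k+1}$. For a sufficiently large $C$, define
$$\chi(a,b)=\min\{1,\Lambda^CG^{-3/2}S_{ab}\},\qquad y(a)=\frac1{S_a}\sum_cZ(a,c)\,\bar x_c .$$
Here $\bar x_c$ is the average of the first $G$ beads of $c$, and $y(a)=x_a$ if $S_a=0$.

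We have $|y(a)-x_a|\le2R$, and $S_{ab}=0$ if $|x_a-x_b|>2R+\Lambda\sqrt{G+T}$. Together with (4.7) and the induction hypothesis, this proves (i) and (ii) with some $R_{k+1}\lesssim\sqrt G$. Lemma 4.4 gives $\|D\chi\|\lesssim K^{-3/2}\gamma=\gamma_{k+1}$.

For a move causing no crossing,
$$D_zy(a)=\frac1{S_a}\sum_cD_zZ(a,c)\,\big(\bar x_c^z-y^z(a)\big)+\frac1{S_a}\sum_cZ(a,c)\,D_z\bar x_c .$$
By (4.6), the first term has norm $O_*(\sqrt G\,\gamma)$. The second is $O_*(G^{-3/2})$ for each of $O_*(G^{3/2})$ moves and vanishes for the others. Therefore
$$\|Dy(a)\|\lesssim\sqrt G\,\gamma+G^{-3/4}\lesssim K^{-3}G^{3/4}\gamma_{k+1},$$
where we used $G^{1/4}\ge K^5$ and $\gamma_{k+1}=K^{30}G^{-3/2}$. There are at most $100/\varepsilon$ levels, so the accumulated exponent of $\Lambda$ depends only on $\varepsilon$. ∎

### 4.6. Harmonic coordinates

*Proof of Theorem 2.1.* **Step 1: slow conductances.** Use Sections 4.2–4.4 with $G=g_m$ and $T=\lfloor N/8\rfloor$. Let $\mathcal A$ consist of the $G$-strands that start at index $\min(i,N-G)$ on the chains of color $m+1$. Let $\zeta_{ab}$ be the left side of (4.8), symmetrized in $a,b$, and set it to zero if it is undefined.

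Until Step 4, measure lengths in units of $\sqrt T$. Put $\mathsf k(x)=e^{-|x|^2/2}$. By (4.6), $\|DS_a\|\lesssim G\gamma_{m-1}$. Since $K/9\le T/G\le K^2$, Lemmas 4.3 and 4.4 give
$$|\zeta_{ab}-\mathsf k(x_a-x_b)|\lesssim\delta:=K^{-1/4},\qquad\|D\zeta_{ab}\|\lesssim K^3\gamma_{m-1}\le\sigma:=K^{38}N^{-3/2}.$$
There is a deterministic $R_*$ with $\Lambda\le R_*\lesssim1$ and the following two properties. First, $\zeta_{ab}$ and $D\zeta_{ab}$ vanish when $|x_a-x_b|\ge R_*/2$. Second, $D_z\zeta_{ab}=0$ unless $z$ is within $R_*$ of $x_a$.

Define $\hat y_a$ by requiring that $\hat y_a-x_a$ be periodic and that
$$\sum_b\zeta_{ab}(\hat y_a-\hat y_b)=0,\qquad\sum_{a\in\mathcal A}(\hat y_a-x_a)=0.\tag{4.12}$$
The first sum runs over nearby periodic images. W.o.p. the weighted graph is connected, so the solution is unique.

To analyze (4.12), tile the torus by congruent boxes of side comparable to one. Subdivide these into congruent cubes of side comparable to $\delta$. Let $n\asymp\sqrt N$ be the intensity of the points $x_a$. W.o.p., the number of points in each cube is its mean times $1+O(\delta)$. Split each cube into equal slabs $E_a$, one for each of its points, ordered by the first coordinate. Set
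$$\mathsf c(x,x')=\frac{\zeta_{ab}}{n^2|E_a||E_b|}\qquad(x\in E_a,\ x'\in E_b),$$
with $\mathsf c=0$ if either cube is empty. W.o.p.,
$$|\mathsf c(x,x')-\mathsf k(x-x')|\le\Lambda^C\delta\,e^{-2|x-x'|/R_*}.\tag{4.13}$$

Let $Y(x)=\hat y_a$ on $E_a$, shifted by a constant so that $V(x)=Y(x)-x$ has mean zero. Then $V$ solves (B.1) with
$$h(x,x')=\big(\mathsf c(x,x')-\mathsf k(x-x')\big)(x'-x).$$
Lemma B.1 gives
$$|V(x)-V(x')|\lesssim\delta(1+|x-x'|)^4.\tag{4.14}$$
In particular, $|\hat y_a-\hat y_b|\lesssim1$ when $|x_a-x_b|\le R_*$.

**Step 2: size of the corrector.** For this step, delete the chains whose diameter exceeds $\Lambda\sqrt N$ in the original units. Then replace each value of $\mathsf c$ by the nearest value satisfying (4.13), and define $V$ through (B.1). W.o.p. these modifications change nothing.

Resample the chains whose first bead lies in the box centered at $x_0$. Because of the cutoffs in the definition of $Z$, the kernel changes only within distance $O_*(1)$ of $x_0$, and only by $O_*(\delta)$. If primes denote the resampled objects, then $V'-V$ solves (B.1) with
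$$h(x,x')=(\mathsf c-\mathsf c')(x,x')\,\big(Y'(x)-Y'(x')\big).$$
By (4.14) and Lemma B.1, $|V'(x)-V(x)|\lesssim\delta\langle x-x_0\rangle^{-2}$. Here $\langle\cdot\rangle$ is one plus the distance to the origin on the torus.

The boxes are independent, and $\langle\cdot\rangle^{-4}$ is summable in dimension three. The Efron–Stein inequality [7] therefore gives $\operatorname{Var}V(x)\lesssim\delta^2$.

The function $\mathbb EV$ has mean zero and is invariant under the lattice of small cubes. By (4.14), it is $O_*(\delta)$. Hence $\mathbb E|V(x)|^2\lesssim\delta^2$. The normalization in (4.12) minimizes $\sum_a|\hat y_a-x_a|^2$ over constant shifts, so
$$\mathbb E\sum_{a\in\mathcal A}|\hat y_a-x_a|^2\lesssim\delta^2\,\mathbb E|\mathcal A|.\tag{4.15}$$
Here and below we put $\hat y=x$ if (4.12) has no unique solution, or if $\max_a|\hat y_a-x_a|$ exceeds the side of the torus. By (4.14), this event is negligible.

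**Step 3: gradient of the corrected position.** For a move causing no crossing, $d_a=D_z\hat y_a$ solves
$$\sum_b\zeta_{ab}(d_a-d_b)=\sum_bD_z\zeta_{ab}\,(\hat y_b^z-\hat y_a^z).$$
This is again an equation of the form (B.1).

Collect the moves located in the box centered at $x_0$ into one $\ell^2$-valued equation. Its source has norm $O_*(\sigma)$ and is supported within $O_*(1)$ of $x_0$. By Lemma B.1, its mean-zero solution has norm $O_*(\sigma\langle x-x_0\rangle^{-2})$. Summing squares over the boxes gives $O_*(\sigma^2)$, uniformly in $x$.

The normalization in (4.12) subtracts the average of this solution over $\mathcal A$, which obeys the same bound. It also adds $|\mathcal A|^{-1}\sum_aD_zx_a$.

**Step 4: conclusion.** Return to the original units. Since $|\mathcal A|\gtrsim L^3/N\ge N^2$, Step 3 gives
$$\|D\hat y_a\|^2\lesssim N\sigma^2+|\mathcal A|^{-1}\lesssim K^{76}N^{-2}.$$
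Now add the tagged chain, with color $m+1$, and let $\Phi=\hat y_a$ for its strand $a$. Note that $|x_a-x_i|^2\lesssim G\le N/K$. The Mecke formula and (4.15) yield
$$\mathbb E|\Phi-x_i|^2\lesssim NK^{-1/2},\qquad\mathbb E\|D\Phi\|^2\lesssim K^{76}N^{-2}.$$
Truncating $\Phi-x_i$ at $2L$ does not affect these bounds. By Lemma 3.3,
$$\mathbb E|x_i(t)-x_i(0)|^2\le\Lambda^C\big(NK^{-1/2}+tK^{76}N^{-2}\big).$$
Choosing $\eta$ small proves the theorem. ∎

## 5. Proof of Theorem 2.2

We keep the other chains fixed and compare the dynamics with a slithering motion of the tagged chain. We let the tagged chain live on a covering torus whose side is any multiple of $L$, with uniform first bead. This does not change the law of its displacement.

Extend the tagged chain to an infinite Gaussian walk and put $A_j=(x_{j+1},\dots,x_{j+N})$. We suppress the other chains from the notation.

### 5.1. Transport of a kink

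**Lemma 5.1.** *For all $\varepsilon',D>0$, all large $N$, and all bounded $F$,*
$$\mathbb E|F(A_1)-F(A_0)|\le N^{1/2+\varepsilon'}\mathcal E(F)^{1/2}+N^{-D}\|F\|_\infty .$$

*Proof.* **Step 1: comparison.** Let $y=(x_2,\dots,x_N)$. Call a point $v$ *free* for the interior slot $l$ if the triangle $(y_l,v,y_{l+1})$ has diameter less than $L/4$ and is not pierced by any bond of $y$ or of the other chains. For end slots, every point is free. Let $\alpha_l$ be the $\pi_l$-measure of the set of free points, and put
$$\mathcal R=\sum_{l=0}^{N-2}(\alpha_l\alpha_{l+1})^{-1}.$$

Draw independent points $v_l$ from $\pi_l$ conditioned to be free, whenever $\alpha_l>0$. Let $F_l$ be the value of $F$ when $v_l$ is inserted in slot $l$. Then $(F_0,F_{N-1})$ has the law of $(F(A_0),F(A_1))$.

A kink move between free points is not cancelled, and $m_l\ge2^{-3/2}$. Hence
$$\mathbb E\sum_l\alpha_l\alpha_{l+1}|F_{l+1}-F_l|^2\le C\mathcal E(F).$$
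For every event $\mathcal O\subset\{\mathcal R<\infty\}$, the Cauchy–Schwarz inequality gives
$$\mathbb E|F_{N-1}-F_0|\le C\big(\mathbb E[\mathcal R\mathbf 1_{\mathcal O}]\,\mathcal E(F)\big)^{1/2}+2\|F\|_\infty\mathbb P(\mathcal O^c).\tag{5.1}$$

**Step 2: the size of the free sets.** Put $o=y_{l+1}$. Condition on everything except the directions $u,u'$ of $y_l-o$ and $y_{l+2}-o$. These directions are independent. On a w.o.p. event $\mathcal O_l$ determined by the conditioning, the following hold:

- Both directions have densities $O_*(1)$.
- The two bonds have length at most $\Lambda$, and $y_{l-1},y_{l+3}\in B(o,2\Lambda)$.
- Only $O_*(1)$ of the fixed bonds meet $B(o,2\Lambda)$.

Take the planes through $o$ containing these fixed bonds, the three coordinate planes through $o$, and a plane through $o,y_{l-1},y_{l+3}$. They divide space into $O_*(1)$ convex cones. Suppose that $u$ lies in a cone of solid angle $\omega$. Consider a triangle $(y_l,v,o)$ inside this cone and inside $B(o,2\Lambda)$. The only bond that can pierce it is $[y_{l+2},y_{l+3}]$.

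That bond lies in a plane containing the fixed line through $o$ and $y_{l+3}$. The planes containing this line sweep the cone monotonically. Let $U$ be the fraction of the solid angle swept before reaching $u$. Whatever the value of $u'$, the direction $u$ lies in a convex subcone that avoids the bond and has solid angle at least $\omega\min(U,1-U)$.

Intersect this subcone with $B(o,1)$ and contract the result by the factor $(2\Lambda)^{-1}$ about $\frac12(y_l+o)$. By convexity, we obtain a set of free points within distance one of the center of $\pi_l$. Consequently,
$$\alpha_l\ge c\Lambda^{-3}\omega\min(U,1-U).$$

The right side does not depend on $u'$. When $u$ is uniform in its cone, $U$ is uniform on $[0,1]$. The symmetric lower bound for $\alpha_{l+1}$ does not depend on $u$. Summing over the cones and using independence, we obtain
$$\mathbb E\big[(\alpha_l\alpha_{l+1})^{-s}\mathbf 1_{\mathcal O_l}\big]\le C_s\Lambda^C\qquad(0<s<1).$$
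Near the ends of the chain, the same argument applies with fewer constraints.

**Step 3: truncation.** Take $\mathcal O=\{\mathcal R\le N^{D'}\}\cap\bigcap_l\mathcal O_l$. For large $D'$, Step 2 with $s=\frac12$ gives $\mathbb P(\mathcal O^c)\le\frac12N^{-D}$. For general $s<1$, it gives
$$\mathbb E[\mathcal R\mathbf 1_{\mathcal O}]\le C_s\Lambda^CN^{1+D'(1-s)}.$$
Choose $s$ close to one and $\eta$ small, and use (5.1). ∎

### 5.2. Relaxation and displacement

*Proof of Theorem 2.2.* Let $(\mathsf P_t)$ be the semigroup and put $\varepsilon'=\varepsilon/10$. For bounded $f$, the function $F=\mathsf P_tf$ satisfies $\mathcal E(F)\le\|f\|_\infty^2/t$. Summing Lemma 5.1 gives, for $j\le2N$ and any $D$,
$$\mathbb E|F(A_j)-F(A_0)|\le\big(2N^{3/2+\varepsilon'}t^{-1/2}+N^{-D}\big)\|f\|_\infty.\tag{5.2}$$

First let $f$ be a coordinate of $\mathbf R/\sqrt{N-1}$, truncated symmetrically at $\Lambda$. Then $f(A_0)$ is centered, and it is independent of $A_N$ and the other chains. Hence
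$$\mathbb E[f\,\mathsf P_tf]=\mathbb E\big[f(A_0)\big(F(A_0)-F(A_N)\big)\big].$$
By (5.2), $\mathsf C_N(t)\le N^{-\varepsilon/4}$ for $t\ge N^{3+\varepsilon}$.

Next let $f=\exp(\mathrm i\kappa\,e\cdot x_1)$, where $e$ is a coordinate vector. Choose the covering torus large enough that $f$ is well defined for some $\kappa\asymp N^{1+2\varepsilon'}t^{-1/2}$. Note that $\kappa\sqrt N\to0$. Put
$$\xi=e\cdot(x_{2N+1}-x_N),\qquad\phi=\mathbb E\,e^{\mathrm i\kappa e\cdot(x_1(t)-x_1(0))}.$$
Given the other chains, $\xi$ is independent of $A_0$, and it is also independent of $A_{2N}$. Therefore
$$\mathbb E\Big[e^{-\mathrm i\kappa e\cdot x_N}\operatorname{sign}(\xi)\big(F(A_{2N})-F(A_0)\big)\Big]=\mathrm i\,\phi\,\mathbb E\sin(\kappa|\xi|).$$
The last expectation is at least $c\kappa\sqrt N$. Since $t\le N^B$, (5.2) gives $|\phi|\le CN^{-\varepsilon'}\le\frac12$. Using $1-\cos r\le r^2/2$, we conclude that
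$$\mathbb E|x_1(t)-x_1(0)|^2\ge\kappa^{-2}\ge c\,tN^{-2-4\varepsilon'} .$$
The right side is much larger than $N$, while $\mathbb E|x_i-x_1|^2\le3N$. The claimed bound therefore holds for every bead. ∎

## 6. Conclusion

For Gaussian chains at any fixed density, the prohibition of crossings changes the Rouse exponents into the reptation exponents. The slowdown already follows from linking between pairs of chains, once it is used collectively and at every scale.

The results determine exponents, in polynomial volumes, for a model without excluded volume or hydrodynamic interaction. The lower bound on the displacement is proved at polynomial times. We have not removed the factors $N^{o(1)}$ or established the intermediate $t^{1/4}$ regime of tube theory.

## Appendix A. A lower bound on linking

**Lemma A.1.** *In the notation of Section 4.3, $\kappa_a\ge cG^2$ w.o.p.*

*Proof.* Give bond $j$ of $a$ the weight $\psi_j=\varphi_{\lfloor j/g\rfloor}$, where $0\le j<G$. Let $\mathbf J$ be the resulting weighted current and $\mathbf b$ its Biot–Savart field. For a standard Gaussian $\xi$, put
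$$h_\xi(x)=\int_0^1\mathbf b(x+s\xi)\cdot\xi\,ds .$$
The increments of $\ell(a,c)$ along $c$ are orthogonal by Lemma 3.2. When $c$ starts from Lebesgue measure on $B(x_a,R)$, each of its beads has density at least $\frac12$ on $B(x_a,R/2)$. Hence
$$\kappa_a\ge cG\int_{B(x_a,R/2)}\mathbb E_\xi h_\xi(x)^2\,dx .$$

For $x$ outside this ball, view $h_\xi(x)$ as a martingale along $a$, stopped on leaving $B(x_a,\Lambda\sqrt G)$. Its $L^p$ norm is at most $C_p\sqrt G\,|x-x_a|^{-2}$. By Minkowski's inequality, the exterior integral is $O_*(\sqrt G)$. It therefore suffices to bound the integral over $\mathbb R^3$ below by $cG$.

The vector $\hat{\mathbf b}(k)$ is orthogonal to $k$ and has length $|k\times\hat{\mathbf J}(k)|/|k|^2$. The component of $\xi$ orthogonal to $k$ is independent of $k\cdot\xi$. Plancherel's theorem gives
$$\int_{\mathbb R^3}\mathbb E_\xi h_\xi^2\ge c\int_{|k|\le1}|\hat{\mathbf b}|^2=c\int_{\mathbb S^2}\int_0^1|\omega\times\hat{\mathbf J}(\lambda\omega)|^2\,d\lambda\,d\omega.\tag{A.1}$$

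Fix $\omega$ and a unit vector $e\perp\omega$, and condition on the one-dimensional walk $z(s)=\omega\cdot a(s)$. Then
$$e\cdot\hat{\mathbf J}(\lambda\omega)=\sum_j\psi_j\xi_jf_j(\lambda),\qquad f_j(\lambda)=\int_j^{j+1}e^{-\mathrm i\lambda z(s)}ds,$$
where the $\xi_j$ are independent standard normal variables. This is a Gaussian vector in $L^2(0,1)$. Its expected squared norm is at least $cG$ w.o.p., since $|f_j|\ge\frac12$ whenever $|z(j+1)-z(j)|\le1$.

Dominating $\mathbf 1_{[0,1]}(\lambda)$ by a Gaussian gives, for real coefficients $t_j$,
$$\Big\|\sum_jt_j\psi_jf_j\Big\|^2\le C\sup_{0\le s\le1}\sum_{j,l}|t_jt_l|\,e^{-(z(j+s)-z(l+s))^2/2}\lesssim\sqrt G\sum_jt_j^2 .$$
The last step uses that $z$ visits every unit interval $O_*(\sqrt G)$ times, by Khasminskii's inequality.

The norm of the Gaussian vector is thus an $O_*(G^{1/4})$-Lipschitz function of $(\xi_j)$. By Gaussian concentration, the inner integral in (A.1) is at least $cG$ w.o.p. By Fubini's theorem, w.o.p. this holds for at least half of the directions $\omega$. ∎

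## Appendix B. A perturbed convolution equation

We work on the rescaled torus of Section 4.6. Kernels on $\mathbb R^3\times\mathbb R^3$ are assumed invariant under simultaneous translation by a period.

**Lemma B.1.** *Let $\mathsf c\ge0$ be symmetric and satisfy (4.13). Let $h$ be antisymmetric, with values in a Hilbert space, and suppose that*
$$|h(x,x')|\le\omega(x)e^{-|x-x'|/R_*},$$
*where $\omega\equiv1$ or $\omega(x)=\langle x-x_0\rangle^{-3}$. Then*
$$\int\mathsf c(x,x')\big(V(x)-V(x')\big)\,dx'=\int h(x,x')\,dx'\tag{B.1}$$
*has a unique bounded periodic solution of mean zero. It satisfies*
$$|V(x)-V(x')|\le\Lambda^C(1+|x-x'|)^4\,\omega(x).$$
*For the second weight, it also satisfies $|V(x)|\le\Lambda^C\langle x-x_0\rangle^{-2}$.*

*Proof.* Uniqueness follows by testing the homogeneous equation with $V$, since $\mathsf c$ is positive near the diagonal.

Suppose first that $\mathsf c(x,x')=\mathsf k(x-x')$. Let $L_*$ be the side of the torus and $p_j$ the periodized Gaussian density of covariance $jI$. Put $\Gamma=\sum_{j\ge1}(p_j-L_*^{-3})$. Gaussian bounds for $j\le L_*^2$ and Fourier decay for $j>L_*^2$ give
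$$|\nabla\Gamma(x)|\le C\langle x\rangle^{-2},\qquad|\nabla^2\Gamma(x)|\le C\langle x\rangle^{-3}.$$
By antisymmetry of $h$, the solution is given by
$$(2\pi)^{3/2}V(x)=\int h(x,x')\,dx'+\frac12\iint\big(\Gamma(x-u)-\Gamma(x-u')\big)h(u,u')\,du'\,du,$$
where $u$ ranges over one period. Both estimates follow from the convolution bounds on the torus,
$$\langle\cdot\rangle^{-3}*\omega\le C(\log L_*)\,\omega,\qquad\langle\cdot\rangle^{-2}*\langle\cdot\rangle^{-3}\le C(\log L_*)\langle\cdot\rangle^{-2}.$$

For general $\mathsf c$, move the term $(\mathsf c-\mathsf k)(V(x)-V(x'))$ to the right side of (B.1). This term is antisymmetric. By (4.13) and the estimate just proved, it satisfies the hypothesis on $h$ with an extra factor $\Lambda^C\delta\le\frac12$. The Neumann series therefore converges and preserves both estimates. ∎
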